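\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\jv}{\langle v\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
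\title[Heat Traces on Submetries]{Traces of heat operators on singular
Riemannian foliations and manifold submetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat operator on the functions that are constant along an
equidistant decomposition of a closed Riemannian manifold. If every member of
the decomposition is a topological manifold, we prove that the trace
$K_B(t)$ has a complete asymptotic expansion in powers of $t^{1/2}$, without
logarithms. This covers every singular Riemannian foliation. No group action,
no smoothness of the decomposition and no condition on the mean curvature is
needed. The hypothesis cannot be removed. If members may have boundary, a
logarithmic term can occur. If their components may have different dimensions,
$K_B(t)$ can contain a contribution of exact order $t^{-1/4}$.
\end{abstract}

\maketitle

\section{Introduction}

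Let $(M,g)$ be a closed, connected, smooth Riemannian manifold. By the theorem
of Minakshisundaram and Pleijel \cite{MP}, the heat trace of $M$ is
$(4\pi t)^{-\dim M/2}$ times an asymptotic power series in $t$. If one keeps
only the functions that descend to a quotient of $M$, the singularities of the
quotient make the problem much harder. For the invariant functions of a compact
group of isometries, Br\"uning and Heintze \cite{BH} obtained an expansion
\begin{equation}\label{old}
\frac{1}{(4\pi t)^{m/2}}\Big(a_0+\sum_{j>0,\ 0\le l\le l_0}
a_{jl}\,t^{j/2}(\log t)^l\Big)\qquad(t\to0),
\end{equation}
where $m$ and $a_0$ are the dimension and the volume of the quotient.

Richardson \cite[Theorem 2.3]{Ri} proved \eqref{old} for the basic heat trace
of a regular Riemannian foliation, by transferring the problem to a group
action on Molino's basic manifold. He showed that the logarithms are absent in
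codimension less than four, and he conjectured that they are always absent
\cite[Conjectures 2.5 and 2.6]{Ri}; see also \cite{BR}. The related singular
oscillatory integrals are studied in \cite{Ram} and \cite{KR}. All of this work
relies on integration over a group. Singular Riemannian foliations need not
come from group actions, even locally (see \cite{Rad}). For these, Lin, Mendes
and Radeschi \cite{LMR} proved Weyl's law, which gives the leading term of the
heat trace, when the leaves are closed and the mean curvature is basic.

We work in a setting that contains all these cases. Suppose that $M$ is
partitioned into closed sets, called \emph{fibers}, that are equidistant:
$\dist(p,L')=\dist(L,L')$ for all fibers $L,L'$ and all $p\in L$. The set $X$
of fibers is then a metric space, and the projection $\sigma:M\to X$ is called
a \emph{submetry}. We call $\sigma$ a \emph{manifold submetry} if every fiber
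is a topological manifold. Here a manifold has no boundary and may be
disconnected, but its components have the same dimension; that dimension may
vary from fiber to fiber. The orbits of a compact group of isometries give an
example, and so do the leaf closures of any regular or singular Riemannian
foliation (\cite{Mo}, \cite{AR}). In general the fibers are only known to be of
class $C^{1,1}$, and the existence of a slice theorem is raised as a question
in \cite[Section 1.3]{KL}.

A function is \emph{basic} if it factors through $\sigma$. Let $L^2_B(M)$ be
the space of basic $L^2$ functions. The \emph{basic Laplacian} $\Delta_B$ is
the self-adjoint operator on $L^2_B(M)$ defined by the form
$\int_M|df|^2\,\mathrm{dvol}$ on $H^1(M)\cap L^2_B(M)$. By the min-max
principle its spectrum is discrete and $K_B(t)=\tr e^{-t\Delta_B}$ is finite.
For the leaf closures of a regular Riemannian foliation, $\Delta_B$ extends the
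essentially self-adjoint operator of \cite{PR}, so $K_B(t)$ is the trace
studied in \cite{Ri}.

Our main result, Theorem~\ref{main}, is that for every manifold submetry
\begin{equation}\label{new}
K_B(t)\sim\frac{1}{(4\pi t)^{m/2}}
\left(a_0+a_1t^{1/2}+a_2t+a_3t^{3/2}+\dots\right),
\end{equation}
where $m=\dim X$ and $a_0=\Vol(X)$ is the $m$-dimensional Hausdorff measure of
$X$. For group actions and regular foliations this says that the logarithms in
\eqref{old} vanish. For general singular Riemannian foliations and manifold
submetries, we know of no complete expansion in the literature, with or without
logarithms.

One would like to have \eqref{new}, or at least \eqref{old}, for all
submetries. We show in Section~\ref{examples} that both statements are false.
Example~\ref{exlog} is a submetry of the round sphere $S^6$ with connected
fibers, two of which are disks, for which
\begin{equation}\label{logterm}
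K_B(t)=\frac1{\sqrt{4\pi t}}\Big(\frac\pi2-\sqrt{\pi t}+t\log t+O(t)\Big).
\end{equation}
In Example~\ref{exquarter} every component of every fiber is a smooth closed
submanifold, but some fibers have components of two different dimensions. There
we find, with constants $c,C>0$ and for small $t$,
\begin{equation}\label{quarter}
c\,t^{-1/4}\le\frac1{8\pi t}+\frac1{4\sqrt{\pi t}}-K_B(t)\le C\,t^{-1/4}.
\end{equation}
Thus neither part of our definition of a manifold can be dropped.

The proof of \eqref{new} replaces the group by a graded algebra. In
Section~\ref{geometry} we show that the basic functions near a fiber are
governed by a single finitely generated algebra $A$ of polynomials on the
normal bundle. This rests on the structure theory of Kapovitch--Lytchak
\cite{KL}, Lytchak--Wilking \cite{LW} and Mendes--Radeschi \cite{MR}. In
Section~\ref{operators} we expand in basic Hermite functions and reduce the
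trace at the scale $t=n^{-2}$ to a trace over the elements of $A$ of degree
$O(n)$. In Section~\ref{expansion} we approximate all the data by polynomials.
The normalized trace then becomes \emph{exactly} a polynomial in $1/n$, and
Markov's inequality carries the expansion over to the original data. This last
step is the polynomial method that Chen, Garza-Vargas, Tropp and van Handel
introduced for random matrices (\cite{CGTV}; see also \cite{CGV}).

\section{Basic Functions Near a Fiber}\label{geometry}

In Sections \ref{geometry}--\ref{expansion}, $\sigma:M\to X$ is a manifold
submetry and $m=\dim X\ge1$; if $m=0$, then $K_B(t)=1$. Functions are real
valued, except where resolvents are taken. We write
$\nabla^2=\sum\partial_{v_i}^2$ on a Euclidean space. We use the following
known results.

\begin{enumerate}
\item[(G1)] Each fiber is a $C^{1,1}$ submanifold of positive reach, and its
normal exponential map is bi-Lipschitz near the zero section. A geodesic that
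is normal to one fiber is normal to every fiber that it meets
(\cite[Theorems 1.1 and 1.9]{KL}, \cite[Section 4.1]{LW}).

\item[(G2)] The vectors normal to the fibers form a closed subset of $TM$ (see
\cite[Sections 3 and 12]{KL}). Indeed, by (G1) the unit speed geodesics normal
to the fibers project to quasigeodesics of the Alexandrov space $X$. A limit of
quasigeodesics of $X$ is a quasigeodesic, and so has unit speed
\cite[Section 5.1]{Pe}. A unit speed geodesic whose projection has unit speed
is normal to the fibers.

\item[(G3)] Over an open dense set $X_{\rm reg}\subset X$, the map $\sigma$ is
a $C^{1,1}$ Riemannian submersion onto an $m$-manifold. The complement of
$X_{\rm reg}$ is a finite union of strata that are locally isometric to
Riemannian manifolds of dimension less than $m$
\cite[Theorems 1.2, 1.6 and 11.1]{KL}.

\item[(G4)] Consider a manifold submetry of a Euclidean space such that $\{0\}$
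is a fiber and the positive dilations permute the fibers. Its fibers are smooth
\cite[Theorem 1.5]{LW}. Its basic polynomials form a finitely generated graded
algebra that separates the fibers. Averaging over the fibers maps polynomials
to basic polynomials, preserves the grading, and commutes with $\nabla^2$
(\cite[Theorem A and its proof]{MR}, extending \cite{LR}). The algebra is
Cohen--Macaulay, by the Hochster--Roberts theorem (see \cite{LMR}).
\end{enumerate}

Fix a fiber $L$ of codimension $k$. Let $\nu_q$ be its normal space at $q$, let
$Y$ be the total space of the normal bundle, and put $Y_\rho=\{|v|\le\rho\}$.
The \emph{slice} at $q$ is $\exp(\nu_q\cap Y_4)$. By (G1), (G2) and
compactness, the following statements hold once $g$ is multiplied by a large
constant. The map $\exp$ is bi-Lipschitz from $Y_4$ onto the closed
$4$-neighborhood of $L$. Each point of this neighborhood is joined to $L$ by a
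unique shortest geodesic. Finally, if $\xi$ is normal to the fiber through such
a point and $\xi^{\rm sl}$ is its component tangent to the slice, then
\begin{equation}\label{transv}
|\xi|\le2\,|\xi^{\rm sl}|.
\end{equation}
The rescaled metric serves only to construct this tube; we do not change
$\Delta_B$. We identify $Y_4$ with its image in $M$.

Cover $L$ by finitely many charts, each with a Lipschitz orthonormal frame of
the normal bundle. These give coordinates $(q,v)$ and derivatives
$\partial_q,\partial_v$. Partition $L$ into Borel sets subordinate to the
cover, and use one chart over each set. This identifies $Y$ with
$L\times\R^k$ as a measure space, with the measure $dq\,dv$, where $dq$ is the
normalized volume of $L$.

\begin{lemma}\label{cone}
There is a partition of $Y$ into compact classes, permuted by the positive
dilations, that agrees on $Y_4$ with the partition into fibers. The set $Z$ of
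classes has a metric for which each map $\tau_q:\nu_q\to Z$ is a manifold
submetry, and $\dim\tau_q^{-1}(z)$ does not depend on $q$. If $u$ is locally
Lipschitz on $Y$ and constant on the classes, then in each chart
\begin{equation}\label{tangential}
|\partial_qu|\le C\,|v|\,|\partial_vu|\qquad\text{almost everywhere}.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is Molino's homothety lemma, whose proof we recall. Let
$v,v'\in Y_4\setminus L$ lie on the same fiber, and let $0<s|v|\le4$. By
equidistance, the fiber through $sv$ contains a point $y$ with
$\dist(y,v')=|1-s|\,|v|$, and $\dist(y,L)=s|v|$. Hence one of $y$ and $v'$ lies
on the shortest geodesic from the other to $L$, so that $y=sv'$. The partition
of $Y_4$ therefore extends to $Y$ by dilation.

Each class meets each $\nu_q$, as one sees by taking a point of a fiber nearest
to $q$. Let $F,F'$ be classes and $v\in F\cap\nu_q$. We claim that
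\begin{equation}\label{blowup}
\lim_{s\to0}s^{-1}\dist_M(sF,sF')=\dist_{\nu_q}(v,F'\cap\nu_q).
\end{equation}
We have $\dist_M(sF,sF')=\dist_M(sv,sF')$, so the upper bound is clear. For the
lower bound, let $sv_s$ be a point of $sF'$ nearest to $sv$. Its foot point is
at distance $O(s)$ from $q$. After passing to a subsequence,
$v_s\to v'\in F'\cap\nu_q$, and in normal coordinates at $q$ the points
$s^{-1}\exp(sv_s)$ converge to $e+v'$ with $e\in T_qL$. Since
$|e+v'-v|\ge|v'-v|$, the claim follows.

The left side of \eqref{blowup} depends only on $F$ and $F'$. It thus defines a
metric on $Z$ for which every $\tau_q$ is a submetry. By \eqref{transv}, a
fiber $L'$ in the interior of $Y_4$ is transverse to every slice. It meets the
slice in a $C^1$ manifold of dimension $\dim L'-\dim L$.

Finally, wherever $u$ is differentiable its gradient is normal to the fiber.
Thus \eqref{transv} gives $|\partial_qu|\le C|\partial_vu|$ almost everywhere
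on $1\le|v|\le2$. Applying this to the functions $u(q,sv)$, $s>0$, we get
\eqref{tangential}.
\end{proof}

Functions on $Y$ that factor through $Z$ will also be called basic. We do not
know whether the submetries $\tau_q$ are congruent to each other. The next
lemma is our substitute for this; compare \cite{AR2}.

\begin{lemma}\label{algebra}
The image $\mu$ of Lebesgue measure under $\tau_q$ does not depend on $q$.
Neither does the algebra $A=\bigoplus A_j$ of basic polynomials of $\tau_q$,
regarded as functions on $Z$, nor the action of $\nabla^2$ on it. The algebra
$A$ has Krull dimension $m$, and its elements are locally Lipschitz on $Y$.
\end{lemma}

\begin{proof}
In the situation of (G4), averaging commutes with $\nabla^2$ on the products of
polynomials with $e^{-|v|^2/2}$. These products form a core, so averaging
commutes with the Euclidean heat semigroup. That semigroup therefore maps
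bounded basic functions to basic functions. Let $S_t$ and $S'_t$ be the
semigroups induced on $Z$ by $\tau_q$ and $\tau_{q'}$.

Consider the submetry
\[
\nu_q\oplus\nu_{q'}\longrightarrow Z\times Z\longrightarrow
(Z\times Z)/\big((z,z')\sim(z',z)\big).
\]
Each of its fibers consists of one or two disjoint compact manifolds, which
have equal dimension by Lemma~\ref{cone}. So (G4) applies to it. For
$f\in C_c(Z)$ the function $f(z)+f(z')$ is basic for this submetry, and hence
\[
S_tf(z)+S'_tf(z')=S_tf(z')+S'_tf(z).
\]
Letting $z'\to\infty$ gives $S_t=S'_t$. At the vertex,
$S_tf(0)=(4\pi t)^{-k/2}\int fe^{-|v|^2/4t}d\mu$, so the two measures agree.
Consequently the operators $\nabla^2$ and $-\nabla^2+|v|^2$ on $L^2(Z,\mu)$ do
not depend on $q$. The eigenfunctions of the second operator span
$Ae^{-|v|^2/2}$. This proves the assertions about independence of $q$.

Generators of $A$ define a polynomial map on $\nu_q$ whose level sets are the
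fibers of $\tau_q$. On an open dense set its rank equals the Krull dimension of
$A$. That set meets the nonempty open part of the slice that lies over
$X_{\rm reg}$, where the fibers have codimension $m$. Hence $\dim A=m$.

Let $a\in A_j$ and $q_0\in L$. Choose points $v_i$ in the unit ball of
$\nu_{q_0}$ at which evaluation gives a basis of the dual of the space of
homogeneous polynomials of degree $j$. Near $v_i$, the fiber of $\sigma$
through $v_i$ is the zero set of a $C^1$ submersion on $M$. In the coordinates
$(q,v)$ this map is Lipschitz in $q$, and its $v$-derivative is continuous and,
by \eqref{transv}, surjective. The implicit function theorem gives Lipschitz
sections $v_i(q)$ through $v_i$ that stay in this fiber. The values
$a(q,v_i(q))$ are constant. By interpolation, the coefficients of $a(q,\cdot)$
are Lipschitz near $q_0$.
\end{proof}

By Lemma~\ref{algebra}, $\cH=L^2(Z,\mu)$ is a closed subspace of $L^2(Y)$. The
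orthogonal projection $\Pi$ onto $\cH$ is obtained by averaging over the fibers
of $\tau_q$ and then integrating in $q$. It is also defined on locally bounded
functions, and it does not increase the supremum norm on any $Y_\rho$. Let
$\cP=\bigoplus\cP_j$ be the graded algebra of polynomials in $v$ with
coefficients in $L^\infty(L)$. By (G4) and Lemma~\ref{algebra},
\begin{equation}\label{reynolds}
\Pi\cP_j=A_j,\qquad\Pi\nabla^2=\nabla^2\Pi,\qquad
\Pi(ap)=a\,\Pi p\quad(a\in A,\ p\in\cP).
\end{equation}

Call a measurable function \emph{admissible} on $Y_\rho$ if, outside a null set
of $q$, it is smooth in $v$ and each of its $v$-derivatives is bounded on
$Y_\rho$. Call it admissible on $Y$ if this holds for every $\rho$. Suppose
that $a$ is admissible on $Y_{\rho'}$ and that $\rho<\rho'$. Cutting $a$ off in
$v$ and truncating its Chebyshev series on a cube, we get $a_d\in\cP_{\le d}$,
depending linearly on $a$, such that
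\begin{equation}\label{jackson}
\|a-a_d\|_{L^\infty(Y_\rho)}\le C_Nd^{-N}\qquad\text{for all }d,N\ge1.
\end{equation}

\begin{lemma}\label{average}
If $w$ is admissible on $Y_4$, then $\Pi w$ is Lipschitz on $Y_3$, and both
$\Pi w$ and $\partial_q\Pi w$ are admissible there.
\end{lemma}

\begin{proof}
On $Y_3$ we have $\Pi w=\Pi w_1+\sum_{d\ge1}p_d$, where
$p_d=\Pi(w_{d+1}-w_d)\in A_{\le d+1}$ is $O(d^{-N})$ for every $N$. By Markov's
inequality on a ball, each $v$-derivative costs a factor $Cd^2$. By
\eqref{tangential}, $\partial_qp_d\in\cP_{\le d+1}$ is also $O(d^{-N})$ for
every $N$, and Markov's inequality applies to it as well. Thus $\sum p_d$ and
$\sum\partial_qp_d$ converge uniformly with all their $v$-derivatives.
\end{proof}

\section{Operators on the Normal Bundle}\label{operators}

\subsection{The Model Operator}

For a positive integer $n$, let $H_n=-n^{-2}\nabla^2+|v|^2$ act on $L^2(Y)$. We
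call its eigenspace for the eigenvalue $(2j+k)/n$ \emph{level $j$}, and we let
$P_j$ be the orthogonal projection onto the levels less than $j$. The Hermite
transform
\[
(\cB_np)(q,v)=n^{k/4}\,\big(e^{-\nabla^2/4}p\big)(q,\sqrt n\,v)\,e^{-n|v|^2/2}
\]
maps $\cP_j$ onto a dense subspace of level $j$. Writing
$\partial_i=\partial_{v_i}$, we have
\begin{equation}\label{ladder}
\cB_n^{-1}v_i\cB_n=n^{-1/2}\big(v_i+\tfrac12\partial_i\big),\qquad
\cB_n^{-1}n^{-1}\partial_i\cB_n=n^{-1/2}\big(\tfrac12\partial_i-v_i\big).
\end{equation}
By \eqref{reynolds}, $\cB_n$ commutes with $\Pi$. Hence $\cH$ is the orthogonal
sum of the spaces $\cB_nA_j$, and $\dim P_j\cH=O(j^m)$. On $A$, the transform
also commutes with $\partial_q$, which acts only on the coefficients.

Let $\cW\subset\cH$ be the form domain of $H_n$, with
$\|u\|_\cW^2=\langle(H_n+1)u,u\rangle$. The space $\cB_nA$ is dense in $\cW$
and consists of locally Lipschitz basic functions. It follows that
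$\cW\subset H^1_{\rm loc}(Y)$ and that \eqref{tangential} holds on $\cW$.

Let $w\,dq\,dv$ and $G$ be the volume element and the cometric of $M$ on $Y_4$.
The exponential map is smooth and the frames are Lipschitz, so $w$ and $G$ are
admissible. They are bounded below by a positive constant, because our
coordinates are bi-Lipschitz. Put $\bar w=\Pi w$ and
$\beta=\frac12d\log\bar w$. Choose a smooth radial function $0\le\zeta\le1$
that equals $1$ on $Y_2$ and is supported in the interior of $Y_3$. For
$u\in\cW$ define
\begin{equation}\label{model}
\cE_n(u)=\int_Y\Big[\zeta\,\frac w{\bar w}\,n^{-2}|du-u\beta|_G^2
+(1-\zeta)\big(n^{-2}|\partial_vu|^2+|v|^2u^2\big)\Big]dq\,dv.
\end{equation}
By \eqref{tangential} and Lemma~\ref{average}, there are constants $c,C>0$
independent of $n$ with
\begin{equation}\label{coercive}
c\|u\|_\cW^2-C\|u\|^2\le\cE_n(u)\le C\|u\|_\cW^2.
\end{equation}
Thus $\cE_n$ defines a self-adjoint operator $Q_n\ge0$ on $\cH$, which has
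$O(n^m)$ eigenvalues in $[0,1]$. We identify a function $f\in L^2_B(M)$
supported in $Y_2$ with $\bar w^{1/2}f\in\cH$. This identification preserves
norms, matches the form domains, and carries the form of $n^{-2}\Delta_B$ to
$\cE_n$.

Put $\jv=(1+|v|^2)^{1/2}$ and
$\bD_nu=(u,\,n^{-1}u,\,n^{-1}\partial_vu,\,n^{-1}\partial_qu)$. Then
\begin{equation}\label{matrix}
\cE_n(u,u')=\langle\ba\,\bD_nu,\bD_nu'\rangle,
\end{equation}
where $\ba$ is a symmetric matrix independent of $n$. By Lemma~\ref{average}
its entries are admissible on $Y$. Outside $Y_3$ they are polynomials in $v$ of
degree at most two. Each component of $\bD_n$ changes the level by at most one.

\subsection{Localization}

From now on $f$ denotes a smooth function supported in $[-1,1]$. We write
$O(n^{-\infty})$ for a quantity whose norm is at most $C_Nn^{-N}$ for every $N$
and all large $n$. In all estimates that involve $f$, each constant is bounded
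by a multiple of some $C^\ell$ norm of $f$.

\begin{lemma}\label{space}
Let $\eta$ be the indicator function of $Y_1$. Let $\phi$ be a smooth radial
function that equals $1$ near $Y_1$ and is supported in the interior of $Y_2$.
Then
\[
\eta f(n^{-2}\Delta_B)=\eta f(Q_n)\phi+O(n^{-\infty}).
\]
If $\chi$ is bounded, basic and supported in $Y_1$, then
\[
\tr\big(\chi f(n^{-2}\Delta_B)\big)=\tr\big(\chi f(Q_n)\big)+O(n^{-\infty}).
\]
\end{lemma}

\begin{proof}
For nonreal $z$ with $|z|\le2$, the resolvent
$\cR=(Q_n-z)^{-1}:\cW^*\to\cW$ has norm $O(|\operatorname{Im}z|^{-1})$. Let
$\psi$ be smooth, radial and constant outside $Y_2$. By \eqref{matrix}, the
form commutator $[Q_n,\psi]:\cW\to\cW^*$ has norm $O(1/n)$ and is supported in
$\supp d\psi$. If $\psi$ vanishes near $Y_1$, choose $\psi'$ with the same
properties and equal to $1$ near $\supp\psi$. Then
$\psi\cR\eta=\cR[Q_n,\psi]\psi'\cR\eta$. Iterating this identity gives
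\[
\|\psi\cR\eta\|_{\cH\to\cW}\le C_Nn^{-N}|\operatorname{Im}z|^{-N-1}.
\]
In the dual of the form domain of $\Delta_B$ we have
$(n^{-2}\Delta_B-z)\phi\cR\eta=\eta+[Q_n,\phi]\cR\eta$. Therefore
\[
\|\phi\cR\eta-(n^{-2}\Delta_B-z)^{-1}\eta\|
\le C_Nn^{-N}|\operatorname{Im}z|^{-N-2}.
\]
We insert this in the Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS} and
take adjoints to obtain the first assertion. The second follows because
$f(n^{-2}\Delta_B)$ and $f(Q_n)$ have rank $O(n^{\dim M})$.
\end{proof}

Next we localize in the level. Using \eqref{coercive}, fix an integer $R\ge1$
and a constant $c>0$ such that
\begin{equation}\label{high}
\cE_n(u)-\|u\|^2\ge c\|u\|_\cW^2\qquad\text{if }u\in\cW\text{ and }P_{Rn}u=0.
\end{equation}
The following is a restricted range inequality, of the kind familiar from
weighted polynomial approximation.

\begin{lemma}\label{range}
Let $a$ be admissible on $Y$, with $|a|\le C\jv^2$. Choose $a_d$ as in
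\eqref{jackson}, with $\rho$ sufficiently large in terms of $R$ and $k$. Then
for large $n$, for $1\le d\le n$ and for $u\in P_{4Rn}L^2(Y)$,
\[
\|\jv(a-a_d)u\|\le C_Nd^{-N}\|u\|.
\]
If $a$ is basic, we may take $a_d\in A$.
\end{lemma}

\begin{proof}
On the levels less than $9Rn$ we have
$\||v|\psi\|^2\le\langle H_n\psi,\psi\rangle\le C_0^2\|\psi\|^2$, where
$C_0^2=18R+k$. Multiplication by $v_i$ raises the level by at most one. Hence
$\||v|^{n+3}\psi\|\le C_0^{n+3}\|\psi\|$ for $\psi\in P_{5Rn}L^2(Y)$. With
$\rho=2C_0$, it follows that
\begin{equation}\label{tail}
\|\jv^3\psi\|_{L^2(Y\setminus Y_\rho)}\le C2^{-n}\|\psi\|.
\end{equation}
Taking $\psi=a_du$, we get $\|a_du\|\le C\|u\|+C2^{-n}\|a_du\|$, so that
$\|a_du\|\le C\|u\|$ for large $n$. Now \eqref{tail}, applied to $u$ and to
$a_du$, bounds the contribution of $Y\setminus Y_\rho$ by $C2^{-n}\|u\|$. On
$Y_\rho$ we use \eqref{jackson}. If $a$ is basic, then $\Pi a_d$ also satisfies
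\eqref{jackson}.
\end{proof}

Let $\cE_{n,d}$ be the form \eqref{matrix} with $\ba$ replaced by $\ba_d$. It
vanishes on pairs of levels that differ by more than $d+2$, so it defines a
symmetric operator $Q_{n,d}:\cB_nA\to\cB_nA$. Let $u\in P_{3Rn}\cH$ and
$u'\in\cB_nA$. By \eqref{tangential}, we have $\|\bD_nu\|\le C\|u\|$ and
$\|\jv^{-1}\bD_nu'\|\le C\|u'\|_\cW$. Lemma~\ref{range} therefore gives
\begin{equation}\label{approx}
|\cE_n(u,u')-\cE_{n,d}(u,u')|\le C_Nd^{-N}\|u\|\,\|u'\|_\cW\qquad(1\le d\le n).
\end{equation}
Put $b=\lfloor\sqrt n\rfloor$ and take $d=b-2$. By density, for $u,u'\in\cW$
and $b\le j\le3Rn$ we obtain
\begin{equation}\label{band}
|\cE_n(P_{j-b}u,(1-P_j)u')|\le O(n^{-\infty})\,\|u\|\,\|u'\|_\cW.
\end{equation}

Let $\widetilde Q_n$ and $\widetilde Q_{n,d}$ be the operators on the
finite-dimensional space $P_{3Rn}\cH$ defined by $\cE_n$ and $\cE_{n,d}$.
Functions of these operators are extended by zero to $\cH$.

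\begin{lemma}\label{level}
We have $f(Q_n)=P_{2Rn}f(\widetilde Q_n)+O(n^{-\infty})$.
\end{lemma}

\begin{proof}
We use the standard hole-filling argument. Let $\psi$ be a unit eigenvector of
either $Q_n$ or $\widetilde Q_n$, with eigenvalue $\lambda\le1$. Put
$\psi_j=(1-P_j)\psi$ and $e_j=\|\psi_j\|_\cW^2$. By \eqref{coercive},
$e_j\le C$. For $Rn\le j\le2Rn$, test the eigenvalue equation against $\psi_j$.
By \eqref{high} and \eqref{band},
\begin{align*}
c\,e_j&\le\cE_n(\psi_j)-\lambda\|\psi_j\|^2
=-\cE_n(\psi_{j-b}-\psi_j,\psi_j)-\cE_n(P_{j-b}\psi,\psi_j)\\
&\le\big(C(e_{j-b}-e_j)^{1/2}+O(n^{-\infty})\big)\,e_j^{1/2}.
\end{align*}
Thus $e_j\le\vartheta e_{j-b}+O(n^{-\infty})$ with a fixed $\vartheta<1$. After
$b$ steps we find that $e_{2Rn}=O(n^{-\infty})$.

It follows that $\psi'=P_{2Rn}\psi$ satisfies
\[
|\cE_n(\psi',u)-\lambda\langle\psi',u\rangle|\le O(n^{-\infty})\|u\|_\cW
\qquad(u\in\cW).
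\]
Indeed, for $P_{3Rn}u$ this comes from the eigenvalue equation, and for
$(1-P_{3Rn})u$ it comes from \eqref{band}. The function
$(1+x)^{1/2}(f(x)-f(\lambda))/(x-\lambda)$ is bounded for $x\ge0$, uniformly in
$\lambda\in[0,1]$. By the spectral theorem, both $f(Q_n)\psi'$ and
$f(\widetilde Q_n)\psi'$ equal $f(\lambda)\psi'+O(n^{-\infty})$.

Hence the self-adjoint operator $T=f(Q_n)-f(\widetilde Q_n)$ satisfies
$T\psi=O(n^{-\infty})$. Each of the two operators has $O(n^m)$ eigenvalues in
$[0,1]$, so $Tf(Q_n)$ and $Tf(\widetilde Q_n)$ are $O(n^{-\infty})$. The same
is then true of $T^2$, and so of $T$. Finally, the bound on $e_{2Rn}$ shows
that $(1-P_{2Rn})f(\widetilde Q_n)=O(n^{-\infty})$.
\end{proof}

\subsection{Partitions of Unity}

A smooth radial function on one tube need not be smooth on $M$, since $L$ is
only $C^{1,1}$. We must show that it is nevertheless admissible in the other
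tubes. Let $\mathcal D$ be the intersection of the domains of all powers of
$\Delta_B$.

\begin{lemma}\label{regularity}
Every element of $\mathcal D$ is continuous and admissible on $Y_1$. Every
smooth radial function supported in $Y_1$ belongs to $\mathcal D$.
\end{lemma}

\begin{proof}
Let $u\in\mathcal D$, and take $f=1$ near $0$. Then
$u=f(n^{-2}\Delta_B)u+O(n^{-\infty})$. By Lemmas \ref{space} and \ref{level},
there are uniformly bounded $u_n\in P_{2Rn}\cH$ with
$\bar w^{1/2}u=u_n+O(n^{-\infty})$ in $L^2(Y_1)$. By Lemma~\ref{algebra}, a
basic function has the same $L^2$ norm on every $\nu_q$. So on the unit ball of
each $\nu_q$ the difference $u_{2n}-u_n$ has $L^2$ norm $O(n^{-\infty})$ and,
by the bound on the levels, $H^\ell$ norm $O(n^\ell)$. By interpolation and the
Sobolev embedding, the sequence $u_{2^i}$ converges uniformly on $Y_1$ with all
its $v$-derivatives. Together with Lemma~\ref{average}, this proves the first
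assertion.

For the second, take $n=1$. Let $\mathcal S$ be the space of Schwartz functions
$\R^k\to L^2(L)$. These are the elements of $L^2(Y)$ whose components in the
levels decrease rapidly. By \eqref{tangential}, $\bD_1$ has norm $O(j+1)$ on
level $j$ of $\cH$, and it changes the level by at most one. Multiplication by
$\ba$ preserves $\mathcal S$. Hence $Q_1=\bD_1^*\ba\bD_1$ preserves
$\mathcal S\cap\cH$. It also preserves the property of being supported in
$Y_1$, and on such functions it agrees with $\Delta_B$. If $\phi$ is the given
radial function, then $\bar w^{1/2}\phi\in\mathcal S\cap\cH$, and so
$\phi\in\mathcal D$.
\end{proof}

Fix a tube as above around every fiber. Let $\cC$ be the algebra of continuous
basic functions on $M$ that are admissible on the part $Y_1$ of every tube. It
contains all smooth basic functions. By Lemma~\ref{regularity} it also contains
the smooth radial functions supported in the part $Y_{1/2}$ of any tube. Choose
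finitely many such functions $\phi_i\ge0$ whose sum is positive on $M$. The
quotients $\phi_i/\sum_j\phi_j$ form a partition of unity in $\cC$. By the
Stone--Weierstrass theorem, $\cC$ is dense in $C(X)$.

\section{The Asymptotic Expansion of the Trace}\label{expansion}

\subsection{Traces on the Algebra of Basic Polynomials}

A linear map between $A$-modules is a \emph{differential operator} if all its
iterated commutators of some fixed length with elements of $A$ vanish. Sums and
compositions of differential operators are differential operators. For a linear
map $T:A\to A$, let $\tr_{<n}T$ be the sum of the traces of its diagonal blocks
$A_j\to A_j$ with $j<n$.

Since $A$ is Cohen--Macaulay of dimension $m$, it is a free module over a
polynomial subalgebra $\R[y_1,\dots,y_m]$, with a finite homogeneous basis
$e_1,\dots,e_r$. The $y_l$ are homogeneous. Replacing them by powers, we may
assume that they have a common degree $\kappa$.

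\begin{lemma}\label{exact}
If $T:A\to A$ is a differential operator, then $\tr_{<n}T$ is given by a
polynomial in $n$ for all $n\in\kappa\N$ with $n>\max\deg e_i$.
\end{lemma}

\begin{proof}
Let $t_i(\alpha)$ be the coefficient of $y^\alpha e_i$ in $T(y^\alpha e_i)$.
The coefficient of $y_ly^\alpha e_i$ in $[T,y_l](y^\alpha e_i)$ is the forward
difference of $t_i$ in the $l$-th variable. In the same way, iterated
commutators give iterated differences. All differences of $t_i$ of a
sufficiently high order therefore vanish, so $t_i$ is a polynomial on
$\mathbb Z_{\ge0}^m$. Now
\[
\tr_{<n}T=\sum_i\sum_{|\alpha|\le N_i}t_i(\alpha),\qquad
N_i=\frac n\kappa-\Big\lfloor\frac{\deg e_i}\kappa\Big\rfloor-1\ge0,
\]
and each inner sum is a polynomial in $N_i$.
\end{proof}

\begin{lemma}\label{fock}
We have $\cB_n^{-1}Q_{n,d}\cB_n=\sum_{l=0}^{d+4}n^{-l/2}T_l$, where the $T_l$
are differential operators on $A$ that do not depend on $n$, and $T_l$ changes
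the degree by integers congruent to $l$ modulo $2$. Multiplication by an
element of $A_{\le d}$ has a representation of the same kind, with $l\le d$.
\end{lemma}

\begin{proof}
Give $\cP$ the inner product pulled back by $\cB_n$. It does not depend on $n$,
the spaces $\cP_j$ are orthogonal, and $\Pi$ is symmetric. By \eqref{ladder},
the adjoint of multiplication by $p\in\cP$ is $p^*=p(q,\frac12\partial_v)$. For
$a\in A$, the operator $a^*$ commutes with $\Pi$ by \eqref{reynolds}, and so it
preserves $A$.

Let $\delta:A\to\cP$ be a component of $\partial_q$. It is a derivation that
preserves the degree. Let $\delta^*:\cP\to A$ be its adjoint, taken degree by
degree. For $a,a'\in A$, the Leibniz rule gives
$\delta(a^*a')=(\delta a)^*a'+a^*\delta a'$. Taking adjoints, we get
\[
\delta^*(ap)-a\,\delta^*p=-\Pi\big((\delta a)p\big)\qquad(p\in\cP).
\]
The right side is $A$-linear in $p$. Thus $\delta^*$ is a differential
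operator. So are $\delta$, $\Pi$, $\partial_i$ and the multiplications by
elements of $\cP$.

After conjugation by $\cB_n$, the components of $\bD_n$ become
\[
1,\qquad n^{-1},\qquad n^{-1/2}\big(\tfrac12\partial_i-v_i\big),\qquad
n^{-1}\delta,
\]
and their adjoints, as maps from $\cP$ to $A$, become
\[
\Pi,\qquad n^{-1}\Pi,\qquad n^{-1/2}\Pi\big(v_i-\tfrac12\partial_i\big),\qquad
n^{-1}\delta^*.
\]
Multiplication by $p\in\cP_{\le d}$ becomes
$p\big(q,n^{-1/2}(v+\frac12\partial_v)\big)$. The lemma follows by composing
these operators.
\end{proof}

\subsection{The Polynomial Method}

The next lemma is a form of the argument of \cite{CGTV} and \cite{CGV}.

\begin{lemma}\label{markov}
Let $\kappa,J$ be positive integers, let $c\ge1$, and let
$\Phi:\kappa\N\to[-1,1]$. Suppose that for every $d\ge1$ there is a polynomial
$p_d$ of degree at most $cd^2$ with
\[
|\Phi(n)-p_d(1/n)|\le d^{-8J-1}\qquad(n\in\kappa\N,\ n\ge cd^2).
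\]
Then there are numbers $c_j$ such that $|c_j|\le C$ and
$|\Phi(n)-\sum_{j<J}c_jn^{-j}|\le Cn^{-J}$, where $C$ depends only on $\kappa$,
$J$ and $c$.
\end{lemma}

\begin{proof}
Put $r_0=p_1$ and $r_i=p_{2^i}-p_{2^{i-1}}$ for $i\ge1$. Then $r_i$ has degree
at most $N_i=c4^i$, and $|r_i(1/n)|\le C2^{-i(8J+1)}$ for $n\in\kappa\N$ with
$n\ge N_i$. Let $\varepsilon_i=1/(4\kappa N_i^2)$, and let $\|\cdot\|_i$ be the
supremum norm on $[0,\varepsilon_i]$. For polynomials of degree at most $N_i$,
Markov's inequality reads $\|r'\|_i\le2N_i^2\varepsilon_i^{-1}\|r\|_i$. Every
point of $[0,\varepsilon_i]$ is within $\kappa\varepsilon_i^2$ of a point $1/n$
of that interval with $n\in\kappa\N$. Hence
$\|r_i\|_i\le C2^{-i(8J+1)}+\frac12\|r_i\|_i$. Applying Markov's inequality $j$
more times, we get
\begin{equation}\label{derivs}
\|r_i^{(j)}\|_i\le C2^{8ij-i(8J+1)}\le C2^{-i}\varepsilon_i^{J-j}
\qquad(0\le j\le J).
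\end{equation}

Define $c_j=\sum_ir_i^{(j)}(0)/j!$. It suffices to consider
$n\ge1/\varepsilon_0$. Let $l$ be the largest index with
$1/n\le\varepsilon_l$. Then $2^{4l}$ is comparable to $n$, so
$\Phi(n)=\sum_{i\le l}r_i(1/n)+O(n^{-J})$. For $i\le l$, replacing $r_i(1/n)$
by its Taylor polynomial of degree $J-1$ costs at most $C2^{-i}n^{-J}$, by
\eqref{derivs}. For $i>l$ we have $\varepsilon_i<1/n$, so \eqref{derivs} bounds
that Taylor polynomial itself by $C2^{-i}n^{-J}$. Summing over $i$ completes
the proof.
\end{proof}

\begin{proposition}\label{semiclassical}
Let $\chi\in\cC$, and let $F$ be a Schwartz function on $\R$. Then
\[
\tr\big(\chi F(h^2\Delta_B)\big)\sim h^{-m}\sum_{j\ge0}b_j(\chi,F)\,h^j
\qquad(h\to0).
\]
\end{proposition}

\begin{proof}
By the partition of unity, we may assume that $\chi$ is supported in the part
$Y_{1/2}$ of one tube. It is then admissible on $Y$. We first treat a function
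$f$ supported in $[-1,1]$, along the sequence $h=1/n$. Put
\[
\Phi(n)=n^{-m}\tr\big(\chi f(n^{-2}\Delta_B)\big),
\]
and let $P$ be the restriction of $P_{2Rn}$ to $\cH$, which has rank $O(n^m)$.
By Lemma~\ref{space} and the adjoint of Lemma~\ref{level},
\[
\Phi(n)=n^{-m}\tr\big(P\chi f(\widetilde Q_n)P\big)+O(n^{-\infty}).
\]
In particular $\Phi$ is bounded.

By \eqref{approx}, $\|\widetilde Q_n-\widetilde Q_{n,d}\|\le C_Nd^{-N}$ for
large $n$ and $d\le n$. Together with \eqref{coercive}, this shows that all
these operators have their spectra in a fixed compact interval. Choose
polynomials $f_d$ of degree at most $d$ that approximate $f$ on this interval
to within $C_Nd^{-N}$. Let $\chi_d\in A_{\le d}$ be given by
Lemma~\ref{range}, and put
\[
\Phi_d(n)=n^{-m}\tr\big(P\chi_df_d(Q_{n,d})P\big).
\]
The operator $Q_{n,d}$ raises the level by at most $d+2$. Hence
$f_d(Q_{n,d})P=f_d(\widetilde Q_{n,d})P$ if $n\ge3d^2$. By Fourier inversion
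and Duhamel's formula,
$\|f(\widetilde Q_n)-f(\widetilde Q_{n,d})\|
\le C\|\widetilde Q_n-\widetilde Q_{n,d}\|$. Also
$\|(\chi-\chi_d)P\|\le C_Nd^{-N}$. So, for a fixed $c\ge m+3$,
\begin{equation}\label{close}
|\Phi(n)-\Phi_d(n)|\le C_Nd^{-N}\qquad(n\ge cd^2).
\end{equation}

By Lemma~\ref{fock}, there are differential operators $T_l$ on $A$, independent
of $n$, such that
\[
\Phi_d(n)=\sum_{l=0}^{d(d+5)}n^{-m-l/2}\tr_{<2Rn}T_l.
\]
For odd $l$ the operator $T_l$ reverses the parity of the degree, so its term
vanishes. By Lemma~\ref{exact}, and after increasing $c$ independently of $d$,
the function $\Phi_d$ agrees for $n\in\kappa\N$, $n\ge c$, with a Laurent
polynomial in $n$ whose exponents are at least $-m-3d^2$. By \eqref{close} it
stays bounded as $n\to\infty$. It is therefore a polynomial in $1/n$ of degree
at most $cd^2$. Lemma~\ref{markov}, applied to a constant multiple of $\Phi$,
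now gives an expansion of $\Phi(n)$ for $n\in\kappa\N$ to any order $J$. Its
coefficients and its error constant are bounded by a multiple of a $C^\ell$
norm of $f$.

We pass to arbitrary $h$. Put $\Psi(h)=h^m\tr(\chi f(h^2\Delta_B))$, and apply
the preceding result to $f(s^2\,\cdot\,)$ for $1\le s\le2$. Uniformly in $s$,
\[
\Psi(s/n)=\sum_{j<J}b_j(s)\,(s/n)^j+O(n^{-J})\qquad(n\in\kappa\N),
\]
with bounded $b_j(s)$. By induction on $j$, each $b_j$ is a uniform limit of
continuous functions of $s$. If $s/s'$ is rational, then $s/n=s'/n'$ for
infinitely many $n,n'\in\kappa\N$, so $b_j(s)=b_j(s')$. Hence each $b_j$ is
constant. Every $h\le1/\kappa$ has the form $s/n$, and we conclude that
\begin{equation}\label{compact}
\Big|\Psi(h)-\sum_{j<J}b_jh^j\Big|\le C\|f\|_{C^\ell}\,h^J,\qquad
|b_j|\le C\|f\|_{C^\ell},
\end{equation}
where $C$ and $\ell$ depend on $J$ but not on $f$.

Finally, a dyadic partition of unity gives
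$F(\lambda)=\sum_{i\ge0}f_i(4^{-i}\lambda)$, with $f_i$ supported in $[-1,1]$
and $\|f_i\|_{C^\ell}=O(2^{-iN})$ for all $\ell$ and $N$. We apply
\eqref{compact} to $f_i$ with $2^{-i}h$ in place of $h$, multiply by $2^{im}$,
and sum over $i$.
\end{proof}

\subsection{The Leading Coefficient}

Let $f\ge0$ be supported in $[-1,1]$. The functional $\chi\mapsto b_0(\chi,f)$
is positive on $\cC$, so it is given by a finite measure $\omega$ on $X$. We
claim that
\begin{equation}\label{leading}
\omega=(2\pi)^{-m}\Big(\int_{\R^m}f(|\xi|^2)\,d\xi\Big)\Vol.
\end{equation}

Suppose first that $L$ lies over $X_{\rm reg}$. Then $k=m$ and each $\tau_q$ is
injective, hence an isometry. An orthonormal basis of $A_1$ gives a Lipschitz
frame in which the basic functions are the functions of $v$ alone. Integrating
\eqref{model} over $L$, we see that $Q_n$ is a semiclassical elliptic operator
on $\R^m$ with smooth coefficients. For $|v|\le2$ its principal symbol is the
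cometric of $X$. The usual semiclassical trace formula \cite[Chapter 9]{DS} and
Lemma~\ref{space} give \eqref{leading} on $X_{\rm reg}$.

Now let $L=\sigma^{-1}(x)$ be arbitrary. Choose a smooth radial function
$U\ge0$ that vanishes for $|v|\le2$ and equals $|v|^2$ for $|v|\ge3$. For fixed
$0<r\le1$, the proof of Lemma~\ref{space} applies to $Q_n+U(v/r)$, with $Y_r$
and $Y_{2r}$ in place of $Y_1$ and $Y_2$. By \eqref{coercive},
\[
Q_n+U(v/r)\ge c\big(-n^{-2}\nabla^2+r^{-2}|v|^2\big)-C,
\]
where $c$ and $C$ do not depend on $r$ or $n$. The oscillator on the right has
the eigenvalues $(2j+k)/(rn)$, with multiplicities $\dim A_j$. So
$f(Q_n+U(v/r))$ has rank at most $C(rn)^m$ for large $n$. Taking for $\chi$ a
radial cutoff function, we find that
\[
\limsup_{r\to0}r^{-m}\,\omega(B(x,r))<\infty\qquad\text{for every }x\in X.
\]
Thus $X$ is the union of the sets $X_i$ of points $x$ such that
$\omega(B(x,r))\le ir^m$ for all $r<1/i$. By the definition of Hausdorff
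measure, a subset of $X_i$ of volume zero is $\omega$-null. By (G3), therefore,
$\omega(X\setminus X_{\rm reg})=0$. This proves \eqref{leading}.

We apply Proposition~\ref{semiclassical} with $\chi=1$, $h=\sqrt t$ and a
Schwartz function $F\ge0$ that equals $e^{-\lambda}$ for $\lambda\ge0$. Summing
\eqref{leading} over the dyadic pieces of $F$ gives
$b_0(1,F)=(4\pi)^{-m/2}\Vol(X)$. This completes the proof of the main theorem.

\begin{theorem}\label{main}
Let $M$ be a closed, connected Riemannian manifold, and let $\sigma:M\to X$ be
a submetry each of whose fibers is a topological manifold without boundary,
with components of equal dimension. Put $m=\dim X$. There are real numbers
$a_j$, with $a_0=\Vol(X)$, such that for every positive integer $J$
\[
K_B(t)=\frac1{(4\pi t)^{m/2}}
\Big(\sum_{j=0}^{J-1}a_j\,t^{j/2}+O\big(t^{J/2}\big)\Big)\qquad(t\to0).
\]
In particular, this holds for every singular Riemannian foliation of $M$, with
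$X$ the space of leaf closures.
\end{theorem}

For a regular foliation, the coarea formula identifies $a_0$ with the
transverse volume $\int_M\Vol(\overline{L_x})^{-1}\,\mathrm{dvol}(x)$ of
\cite{Ri}. The Mellin transform yields the following consequence.

\begin{corollary}
Under the hypotheses of Theorem~\ref{main}, the sum
$\zeta_B(s)=\sum\lambda^{-s}$ over the nonzero eigenvalues of $\Delta_B$
extends meromorphically to $\mathbb C$. Its poles are simple and lie among the
points $(m-j)/2$, $j\ge0$. It is holomorphic at $0,-1,-2,\dots$, so the
determinant $\exp(-\zeta_B'(0))$ is defined.
\end{corollary}

\begin{remark}
In the proof of Proposition~\ref{semiclassical}, the metric that defines
$\Delta_B$ enters only through the admissibility and positivity of $w$ and $G$.
The expansion, apart from the value of $a_0$, therefore remains valid if
$\Delta_B$ is formed with an arbitrary smooth metric on $M$. The fibers need
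only be equidistant for \emph{some} smooth metric.
\end{remark}

\section{Examples}\label{examples}

The terms with odd $j$ in Theorem~\ref{main} do occur, even for connected
groups. For the action of $SO(3)$ on $S^3$ with two fixed points, we have
$K_B(t)=\sum_{j\ge1}e^{-(j^2-1)t}$, and so $a_1=-\sqrt\pi$. We now turn to
submetries that do not satisfy the hypothesis of the theorem. The first example
is a spherical version of the distance function from a ray, a standard submetry
that is not a manifold submetry (see \cite{KL}, \cite{LW}).

\begin{example}\label{exlog}
Write the points of $S^6$ as $(x,s,y)\in\R^3\times\R\times\R^3$, put
$s_\pm=\max(\pm s,0)$, and define $\theta:S^6\to[0,\pi/2]$ by
\[
\cos^2\theta=|x|^2+s_+^2,\qquad\sin^2\theta=|y|^2+s_-^2.
\]
On each hemisphere $\pm s\ge0$, the function $\theta$ is the distance from a
great subsphere, so it is $1$-Lipschitz. Every point can be written as
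$e\cos\theta+e'\sin\theta$ with $e\perp e'$, $\theta(e)=0$ and
$\theta(e')=\pi/2$. Along the arc from $e$ to $e'$, the function $\theta$ is
the arc length. Hence $\theta$ is a submetry. The two extreme fibers are closed
three-dimensional hemispheres, and the others are homeomorphic to $S^5$.

Adding the contributions of $s>0$ and $s<0$, we see that the volume pushes
forward to a constant multiple of $w\,d\theta$, where
\[
w=\cos^2\theta\,\sin^2\theta\,(\cos\theta+\sin\theta).
\]
Thus $\Delta_B$ is defined by the form $\int(f')^2w\,d\theta$ on
$L^2(w\,d\theta)$. Since $w$ has double zeros at the endpoints, the functions
that vanish near them are dense in the form domain. We have
$\sqrt w=\theta+\theta^2/2+O(\theta^3)$ at $0$, and $w$ is symmetric about
$\pi/4$. Multiplication by $\sqrt w$, together with Hardy's inequality,
therefore identifies $\Delta_B$ with $H=H_0+V$. Here $H_0$ is the Dirichlet
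Laplacian of $[0,\pi/2]$ and
\[
V=\frac{(\sqrt w)''}{\sqrt w}=\frac1\theta+\frac1{\pi/2-\theta}+O(1).
\]
Duhamel's formula gives
\[
K_B(t)=\tr e^{-tH_0}-t\tr\big(Ve^{-tH_0}\big)
+\int_{s_1+s_2+s_3=t}\tr\big(e^{-s_1H}Ve^{-s_2H_0}Ve^{-s_3H_0}\big)\,ds_2\,ds_3.
\]
By Hardy's inequality, $\|Ve^{-sH_0}\|\le Cs^{-1/2}$. The operators $e^{-sH_0}$
and $e^{-sH}$ have trace norm $O(s^{-1/2})$, and one of the $s_i$ is at least
$t/3$. So the last integrand is $O((t\,s_2s_3)^{-1/2})$, and the integral is
$O(t^{1/2})$.

By the method of images,
$\tr e^{-tH_0}=(4\pi t)^{-1/2}(\pi/2-\sqrt{\pi t})+O(e^{-c/t})$. For
$\theta\le\pi/4$, the kernel of $e^{-tH_0}$ on the diagonal is
$(4\pi t)^{-1/2}(1-e^{-\theta^2/t})+O(\theta e^{-c/t})$, and
\[
\int_0^{\pi/4}\big(1-e^{-\theta^2/t}\big)\frac{d\theta}\theta
=-\frac12\log t+O(1).
\]
The other endpoint contributes the same amount. This proves \eqref{logterm}.
\end{example}

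In the second example, all the components of the fibers are smooth closed
submanifolds. What fails is Lemma~\ref{algebra}.

\begin{example}\label{exquarter}
Choose a smooth function $\varphi$ on $[0,1]$ that is positive on $(0,1]$,
equals $r$ near $r=0$, and equals $1$ near $r=1$. On the closed
$(a+1)$-dimensional ball take the metric $dr^2+\varphi(r)^2g_{S^a}$.
Identifying antipodal boundary points gives a smooth metric on $\R P^{a+1}$,
for which $r$ is a submetry onto $[0,1]$. Let $M=\R P^3\times\R P^5$, with the
radial coordinates $x$ and $y$, and let
\[
\sigma:M\longrightarrow[0,1]^2\longrightarrow
X=[0,1]^2/\big((x,y)\sim(1-x,1-y)\big).
\]
This is a submetry onto a flat orbifold. The fiber over the corner
$o=(0,1)\sim(1,0)$ is the disjoint union of $\R P^4$ and $\R P^2$.

The volume pushes forward to a constant multiple of $w\,dx\,dy$, where
\[
w=\varphi(x)^2\varphi(y)^4+\varphi(1-x)^2\varphi(1-y)^4.
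\]
This function has zero normal derivative on the boundary, and it vanishes only
at $o$. Near $o$ it equals $x^2+z^4$, where $z=1-y$. A point has zero capacity,
so the functions that vanish near $o$ are dense in the form domain.
Multiplication by $\sqrt w$ identifies $\Delta_B$ with the operator obtained by
closing the form of $H_0+V$ on such functions. Here $H_0$ is the flat Neumann
Laplacian of $X$, and $V=\nabla^2\sqrt w/\sqrt w$. The potential is bounded
away from $o$, and near $o$
\[
V=\frac{z^4+6x^2z^2+2z^6}{(x^2+z^4)^2}.
\]
By the method of images, for $t\le1$ the heat kernel $k_t$ of $H_0$ satisfies
$k_t(p,p)\ge(4\pi t)^{-1}$ and $k_t(p,p')\le Ct^{-1}e^{-\dist(p,p')^2/Ct}$. Its
trace is
\[
K_0(t)=\sum_{i,j\ge0,\ i+j\text{ even}}e^{-\pi^2(i^2+j^2)t}
=\frac1{8\pi t}+\frac1{4\sqrt{\pi t}}+O(1).
\]

Let $E=\{x\le t^{1/2},\ t^{1/4}\le z\le2t^{1/4}\}$, a set of area $t^{3/4}$.
For small $t$ we have $V\ge ct^{-1}1_E-C$. The min-max principle and the
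Golden--Thompson inequality give
\[
K_B(t)\le e^{Ct}\int_Xk_t(p,p)\,e^{-c1_E(p)}\,dp\le K_0(t)-c't^{-1/4}+O(1).
\]

For the opposite bound, let $\Omega=\{x\le t^{1/2},\ z\le t^{1/4}\}$. Let
$H_0'$ be obtained from $H_0$ by requiring functions to vanish on $\Omega$, and
let $k'_t$ be its heat kernel. By the maximum principle,
$0\le k_t(p,p)-k'_t(p,p)\le Ct^{-1}e^{-\dist(p,\Omega)^2/Ct}$. Integrating, we
get $\tr e^{-tH_0'}\ge K_0(t)-Ct^{-1/4}$. The min-max principle and Jensen's
inequality in an eigenbasis of $H_0'$ give
\[
K_B(t)\ge\tr e^{-t(H_0'+V)}\ge\tr e^{-tH_0'}-t\tr\big(Ve^{-tH_0'}\big)
\ge\tr e^{-tH_0'}-C\int_{X\setminus\Omega}|V|.
\]
Near $o$ we have $\int V\,dx\le Cz^{-2}$, which we use for $z\ge t^{1/4}$. For
$z\le t^{1/4}$ and $x\ge t^{1/2}$ we use $V\le C(z^4x^{-4}+z^2x^{-2})$. Both
regions contribute $O(t^{-1/4})$ to the last integral. This proves
\eqref{quarter}. In particular, this $K_B(t)$ has no expansion of the form
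\eqref{old}.
\end{example}

\begin{thebibliography}{99}

\bibitem{AR2} M. M. Alexandrino and M. Radeschi, \emph{Isometries between leaf
spaces}, Geom. Dedicata \textbf{174} (2015), 193--201.

\bibitem{AR} M. M. Alexandrino and M. Radeschi, \emph{Closure of singular
foliations: the proof of Molino's conjecture}, Compos. Math. \textbf{153}
(2017), 2577--2590.

\bibitem{BH} J. Br\"uning and E. Heintze, \emph{The asymptotic expansion of
Minakshisundaram--Pleijel in the equivariant case}, Duke Math. J. \textbf{51}
(1984), 959--980.

\bibitem{BR} J. Br\"uning and K. Richardson, \emph{Some remarks on equivariant
elliptic operators and their invariants}, arXiv:1908.05165.

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel,
\emph{A new approach to strong convergence}, arXiv:2405.16026.

\bibitem{CGV} C.-F. Chen, J. Garza-Vargas and R. van Handel, \emph{A new
approach to strong convergence II. The classical ensembles}, arXiv:2412.00593.

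\bibitem{DS} M. Dimassi and J. Sj\"ostrand, \emph{Spectral asymptotics in the
semi-classical limit}, London Math. Soc. Lecture Note Ser. 268, Cambridge Univ.
Press, 1999.

\bibitem{KL} V. Kapovitch and A. Lytchak, \emph{The structure of submetries},
Geom. Topol. \textbf{26} (2022), 2649--2711; arXiv:2007.01325.

\bibitem{KR} B. K\"uster and P. Ramacher, \emph{Asymptotic expansion of
generalized Witten integrals for Hamiltonian circle actions}, arXiv:1910.04752.

\bibitem{LMR} S. Lin, R. A. E. Mendes and M. Radeschi, \emph{A Weyl's law for
singular Riemannian foliations with applications to invariant theory},
arXiv:2312.06533.

\bibitem{LR} A. Lytchak and M. Radeschi, \emph{Algebraic nature of singular
Riemannian foliations in spheres}, J. Reine Angew. Math. \textbf{744} (2018),
265--273.

\bibitem{LW} A. Lytchak and B. Wilking, \emph{Smoothness of submetries},
arXiv:2411.15324.

\bibitem{MR} R. A. E. Mendes and M. Radeschi, \emph{Laplacian algebras,
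manifold submetries, and the inverse invariant theory problem}, Geom. Funct.
Anal. \textbf{30} (2020), 536--573.

\bibitem{MP} S. Minakshisundaram and \AA. Pleijel, \emph{Some properties of the
eigenfunctions of the Laplace-operator on Riemannian manifolds}, Canad. J.
Math. \textbf{1} (1949), 242--256.

\bibitem{Mo} P. Molino, \emph{Riemannian foliations}, Progr. Math. 73,
Birkh\"auser, Boston, 1988.

\bibitem{PR} E. Park and K. Richardson, \emph{The basic Laplacian of a
Riemannian foliation}, Amer. J. Math. \textbf{118} (1996), 1249--1275.

\bibitem{Pe} A. Petrunin, \emph{Semiconcave functions in Alexandrov's
geometry}, Surv. Differ. Geom. \textbf{11} (2007), 137--201.

\bibitem{Rad} M. Radeschi, \emph{Clifford algebras and new singular Riemannian
foliations in spheres}, Geom. Funct. Anal. \textbf{24} (2014), 1660--1682.

\bibitem{Ram} P. Ramacher, \emph{Singular equivariant asymptotics and Weyl's
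law}, arXiv:1001.1515.

\bibitem{Ri} K. Richardson, \emph{Traces of heat operators on Riemannian
foliations}, Trans. Amer. Math. Soc. \textbf{362} (2010), 2301--2337;
arXiv:0710.1324.

\end{thebibliography}

\end{document}
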